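\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{exam}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{rem}[theorem]{Remark}

\def\SL{\mathrm{SL}}
\def\Tr{\mathrm{Tr}}
\def\en{\mathrm{en}}
\def\sB{\mathsf{B}}
\def\sU{\mathsf{U}}
\def\sT{\mathsf{T}}
\def\sW{\mathsf{W}}

\title{Thin bases in finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basis of order $h$ of a finite group $G$ is a subset $A$ such that every element of $G$ is a product of $h$ elements of $A$. In 1937 Rohrbach asked whether every group of order $n$ has such a basis with at most $c(h)n^{1/h}$ elements. This was known for $h=2$ and, for general $h$, when all composition factors are cyclic or alternating. We answer the question affirmatively for all $h$ and all groups, with $c(h)$ linear in $h$, which is the best possible growth. We replace the group by a pair $(G,H)$ and construct a transversal of $H$ one double coset at a time. We also prove that every set of at most $\sqrt n$ elements in a group of order $n$ lies in $BB$ for some $B$ of size at most $(4+o(1))\sqrt n\log\log n/\log n$, and that the constant $4$ cannot be lowered for any sequence of groups. This answers a question of Alon, Bukh and Sudakov. Both results use the classification of finite simple groups.
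\end{abstract}

\section{Introduction}

Groups and graphs are finite throughout, and logarithms are natural. For subsets $A_1,\ldots,A_h$ of a group $G$, let $A_1\cdots A_h$ be the set of products $a_1\cdots a_h$ with $a_i\in A_i$, and write $A^h$ when every $A_i$ equals $A$. A subset $A$ is a \emph{basis of order $h$} of $G$ if $A^h=G$. If $|G|=n$, such a basis has at least $n^{1/h}$ elements, and bases that exceed this bound by a factor depending only on $h$ are called \emph{thin}. A basis $A$ of order $h$ gives a Cayley graph on $G$ of diameter at most $h$ and valency at most $2|A|$. So a thin basis gives a Cayley graph whose order is within a constant factor of the Moore bound.

Rohrbach \cite{R1,R2} constructed thin bases of cyclic groups, and asked whether for each $h\geq2$ there is a constant $c(h)$ such that every group of order $n$ has a basis of order $h$ with at most $c(h)n^{1/h}$ elements; see \cite{Na} for this formulation. Jia gave a positive answer for abelian groups \cite{J1} and nilpotent groups \cite{J2}. Bertram and Herzog \cite{BH} treated $h=2$ for several classes of groups. The case $h=2$ was settled for all groups by Finkelstein, Kleitman and Leighton \cite{FKL} and by Kozma and Lev \cite{KL1}, using the classification of finite simple groups. For general $h$, Kozma and Lev \cite{KL2} obtained the bound $(2h-1)n^{1/h}$ when every composition factor is cyclic or alternating, and Nathanson \cite{Na} obtained $O_h((n\log n)^{1/h})$ for all groups. To our knowledge these are the best earlier results, and the question was open for general $h$.

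Randomly chosen sets do need the logarithmic factor, as the thresholds found by Christofides, Markstr\"om and Savvidou \cite{CMS} show. There are also constructions that approach the Moore bound, by Cayley graphs of small diameter \cite{BSS} and very recently by vertex-transitive graphs of any fixed diameter \cite{CK}. In those constructions the group is chosen to suit the purpose, whereas in Rohrbach's problem it is prescribed.

A companion problem concerns subsets. A set $B\subseteq G$ is a \emph{basis of the subset} $A$ if $A\subseteq BB$. For a group $G$ of order $n$, let $\en(G)$ be the least $b$ such that every subset with at most $\sqrt n$ elements has a basis with at most $b$ elements. Erd\H{o}s and Newman \cite{EN} studied the analogous quantity for the integers up to $n$ and asked whether it is $o(\sqrt n)$. Alon, Bukh and Sudakov \cite{ABS} proved that it is. They showed that $\en(G)\leq50\sqrt n\log\log n/\log n$ for large groups in several classes, including the solvable and the symmetric groups, and raised the question whether this extends to all groups.

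Pairs and transversals also appear in the work of Wang and Zhang \cite{WZ} on perfect codes. They pass from a group $G$ to a pair $(G,H)$ with $H\leq G$, and express a covering property of the cosets of $H$ by the existence of a transversal of a special form. They then examine the transversal on each double coset, and carry the property between a pair, its subgroups and its quotients. Our argument has a similar outline, although we need none of their theorems. Their transversal $X$ has to satisfy $XH=HX^{-1}$, while ours has to lie in a product of sets of prescribed sizes. Groups of Lie type may have no proper subgroup of index as small as $n^{1/h}$, so that ordinary transversals are too large to serve as factors. We show that a transversal can be broken into factors of any sizes once $G$ is a union of boundedly many double cosets $PgH$ with $P$ solvable, and that every simple group has such a decomposition with $H$ proper.

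Section \ref{sec:pre} defines splittable pairs and collects some tools. In Section \ref{sec:groups} we prove that, with $C=480^2$, every group of order $n=x_1\cdots x_h$ (where the $x_i\geq1$ are real) is a product $A_1\cdots A_h$ with $|A_i|\leq Cx_i$ (Theorem \ref{main}). This solves Rohrbach's problem with $c(h)=Ch$ (Corollary \ref{rohrbach}). In Section \ref{sec:subsets} we prove that $\en(G)=(4+o(1))\sqrt n\log\log n/\log n$ for all groups (Theorem \ref{en}). Section \ref{sec:ep} contains examples, one of which shows that $c(h)$ must grow linearly, and some open problems.

\section{Preliminaries}
\label{sec:pre}

For an element $g$ of a group and a positive integer $a$, put $[g]_a=\{1,g,\ldots,g^{a-1}\}$. If $P,H\leq G$, then the double cosets $PgH$ correspond to the orbits of $P$ on the left cosets of $H$. A \emph{point} of a vector space is a one-dimensional subspace.

By the classification, a simple group is cyclic of prime order, alternating, of Lie type, or one of $27$ further groups (the sporadic groups and the Tits group), each of order less than $10^{54}$. We refer to \cite{Ta} for the classical groups and Witt's extension theorem. The following facts can be found in \cite[Chapters 8, 13 and 14]{Ca}.

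\begin{pro}\label{lie}
Let $S$ be a simple group of Lie type in characteristic $p$, and let $\sB$ and $\sW$ be the Borel subgroup and the Weyl group of its $BN$-pair.
\begin{enumerate}
\item $\sB=\sU\rtimes\sT$ is the normalizer of a Sylow $p$-subgroup $\sU$, and $\sT$ is abelian. For a fixed type and rank, $|\sT|$ tends to infinity with the order of the field.
\item $S=\bigcup_{w\in\sW}\sU w\sB$.
\item If $\sW_J$ is a proper standard parabolic subgroup of $\sW$, then $H=\sB\sW_J\sB$ is a proper subgroup of $S$, and $S$ is a union of $|\sW:\sW_J|$ double cosets $\sB gH$.
\end{enumerate}
\end{pro}

\begin{defi}
Let $H\leq G$ and $c\geq1$. The pair $(G,H)$ is \emph{$c$-splittable} if, for every $r\geq1$ and all real numbers $y_1,\ldots,y_r\geq1$ with $y_1\cdots y_r\geq|G:H|$, there are subsets $B_1,\ldots,B_r$ of $G$ such that
\[
G=B_1\cdots B_rH\quad\text{and}\quad |B_i|\leq cy_i\ \text{ for all } i.
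\]
\end{defi}

\begin{rem}\label{union}
The equality says that $B_1\cdots B_r$ contains a left transversal of $H$. If $(G,1)$ is $c$-splittable, we may take $r=h$ and $y_i=|G|^{1/h}$. Then $B_1\cup\cdots\cup B_h$ is a basis of order $h$ with at most $ch|G|^{1/h}$ elements.
\end{rem}

The first lemma below is the usual covering by random translates. The second is the kind of splitting that underlies the solvable case in \cite{KL2}.

\begin{lem}\label{cover}
Let $A$ and $Z$ be subsets of a group $G$ of order $n$, and let $t$ be a positive integer. There is a set $T\subseteq G$ with $|T|\leq t$ and $|A\setminus ZT|\leq|A|e^{-t|Z|/n}$. The same statement holds with $TZ$ in place of $ZT$.
\end{lem}
\begin{proof}
Let $T$ consist of $t$ independent uniformly random elements. A given element lies outside $ZT$ with probability $(1-|Z|/n)^t\leq e^{-t|Z|/n}$, and likewise for $TZ$. Now take expectations.
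\end{proof}

We shall combine this lemma with the inequality
\begin{equation}\label{concave}
1-e^{-2u}\geq u\qquad(0\leq u\leq1/2),
\end{equation}
which follows from concavity.

\begin{lem}\label{prog}
Let $X=[g_1]_{n_1}\cdots[g_s]_{n_s}$, where $g_1,\ldots,g_s\in G$. If $y_1,\ldots,y_r\geq1$ and $y_1\cdots y_r\geq n_1\cdots n_s$, then $X\subseteq B_1\cdots B_r$ for some subsets $B_i$ of $G$ with $|B_i|\leq2y_i$.
\end{lem}
\begin{proof}
We use induction on $r$. If $y_1\geq n_1\cdots n_s$, which includes the case $r=1$, take $B_1=X$ and $B_i=\{1\}$ for $i>1$. Otherwise choose $j$ with $n_1\cdots n_{j-1}\leq y_1<n_1\cdots n_j$, and set
\[
u=\frac{y_1}{n_1\cdots n_{j-1}},\qquad b=\lfloor n_j/u\rfloor,\qquad a=\lceil n_j/b\rceil.
\]
Here $1\leq u<n_j$, so $b\geq1$. We claim that $a\leq2u$. This is clear if $a=1$. If $a\geq2$, then
\[
2n_j\geq2(a-1)b+2=a(b+1)+(a-2)(b-1)\geq a(b+1)>an_j/u,
\]
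which proves the claim. Hence $B_1=[g_1]_{n_1}\cdots[g_{j-1}]_{n_{j-1}}[g_j]_a$ has at most $2y_1$ elements. Since $ab\geq n_j$, we have $[g_j]_{n_j}\subseteq[g_j]_a[g_j^a]_b$. Therefore $X\subseteq B_1X'$, where
\[
X'=[g_j^a]_b[g_{j+1}]_{n_{j+1}}\cdots[g_s]_{n_s}.
\]
As $bn_{j+1}\cdots n_s\leq n_1\cdots n_s/y_1\leq y_2\cdots y_r$, the induction hypothesis applied to $X'$ provides $B_2,\ldots,B_r$.
\end{proof}

\section{Thin bases of groups}
\label{sec:groups}

We begin with a sufficient condition for a pair to be splittable. It places no restriction on the structure of $H$.

\begin{theorem}\label{double}
Let $P,H\leq G$ with $P$ solvable. If $G$ is a union of $m$ double cosets $PgH$, then $(G,H)$ is $2m$-splittable.
\end{theorem}
\begin{proof}
Choose a series $P=P_0\trianglerighteq P_1\trianglerighteq\cdots\trianglerighteq P_s=1$ and elements $g_j$ with $P_{j-1}=\langle g_j\rangle P_j$. Let $t\in G$ and consider the coset $\omega=tH$. Since $P_j$ is normal in $P_{j-1}$, the element $g_j$ permutes the $P_j$-orbits contained in $P_{j-1}\omega$ in a single cycle, say of length $n_j$. Thus
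\[
P_{j-1}\omega=[g_j]_{n_j}P_j\omega\quad\text{and}\quad|P_{j-1}\omega|=n_j|P_j\omega|.
\]
Set $X_t=[g_1]_{n_1}\cdots[g_s]_{n_s}$. It follows that $PtH=X_ttH$ and $n_1\cdots n_s=|P\omega|\leq|G:H|$. So $X_tt$ is a left transversal of $H$ in the double coset $PtH$.

Now let $y_1,\ldots,y_r\geq1$ with $y_1\cdots y_r\geq|G:H|$, and let $T$ be a set of representatives of the double cosets. By Lemma \ref{prog}, for each $t\in T$ we have $X_t\subseteq B_{t,1}\cdots B_{t,r}$ with $|B_{t,i}|\leq2y_i$. Put
\[
B_i=\bigcup_{t\in T}B_{t,i}\quad(i<r),\qquad B_r=\bigcup_{t\in T}B_{t,r}t.
\]
Then $|B_i|\leq2my_i$ for all $i$, and $B_1\cdots B_r$ contains the left transversal $\bigcup_{t\in T}X_tt$ of $H$ in $G$.
\end{proof}

The next theorem joins splittable pairs along a chain of subgroups. The constant obtained does not depend on the length of the chain, because a step that falls within a single factor can be covered by an exact transversal.

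\begin{theorem}\label{chain}
Let $G=G_0>G_1>\cdots>G_s=H$. If every pair $(G_{j-1},G_j)$ is $c$-splittable, then $(G,H)$ is $c^2$-splittable.
\end{theorem}
\begin{proof}
The case $G=H$ is trivial. Let $x_1,\ldots,x_h\geq1$ have product at least $|G:H|>1$. By decreasing these numbers we may assume that their product equals $|G:H|$. An index with $x_i=1$ can be given the set $\{1\}$, so we may also assume that every $x_i>1$. Consider the two partitions of $(0,\log|G:H|]$ into the intervals
\[
I_i=\bigl(\log(x_1\cdots x_{i-1}),\log(x_1\cdots x_i)\bigr]
\quad\text{and}\quad
J_j=\bigl(\log|G:G_{j-1}|,\log|G:G_j|\bigr].
\]
Below, $(i,j)$ ranges over the pairs with $I_i\cap J_j\neq\emptyset$, and products are taken in increasing order of the index. Define $y_{ij}$ by letting $\log y_{ij}$ be the length of $I_i\cap J_j$. Then $\prod_jy_{ij}=x_i$ and $\prod_iy_{ij}=|G_{j-1}:G_j|$.

For each $j$ we choose sets $B_{ij}$ with $G_{j-1}=(\prod_iB_{ij})G_j$. If $J_j$ is contained in some $I_i$, let $B_{ij}$ be a left transversal of $G_j$ in $G_{j-1}$, so that $|B_{ij}|=y_{ij}$. Otherwise use the hypothesis to obtain $|B_{ij}|\leq cy_{ij}$.

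Whether the pairs $(i,j)$ are sorted first by $j$ or first by $i$, the intervals $I_i\cap J_j$ are listed from left to right. Therefore
\[
G=\Bigl(\prod_j\prod_iB_{ij}\Bigr)H=\Bigl(\prod_i\prod_jB_{ij}\Bigr)H.
\]
Set $A_i=\prod_jB_{ij}$. At most two of the intervals $J_j$ meet $I_i$ without being contained in it. Hence $|A_i|\leq c^2\prod_jy_{ij}=c^2x_i$.
\end{proof}

\begin{lem}\label{quot}
Let $N\leq H\leq G$ with $N$ normal in $G$. If $(G/N,H/N)$ is $c$-splittable, then so is $(G,H)$.
\end{lem}
\begin{proof}
The two pairs have the same index. Given suitable subsets of $G/N$, replace each of their elements by one preimage. The resulting sets satisfy $G=B_1\cdots B_rHN=B_1\cdots B_rH$.
\end{proof}

For groups of bounded order we can afford a logarithmic loss, as in \cite{Na}.

\begin{lem}\label{small}
If $|G|=n\geq3$, then $(G,1)$ is $(2\log n+1)$-splittable.
\end{lem}
\begin{proof}
Let $y_1,\ldots,y_r\geq1$ have product at least $n$, and put $\delta_j=\min\{y_1\cdots y_j/n,1/2\}$. We choose $B_1,\ldots,B_{r-1}$ in turn so that $|B_1\cdots B_j|\geq\delta_jn$. This holds for the empty product $\{1\}$. Since $\delta_j\leq y_j\delta_{j-1}$, Lemma \ref{cover} and \eqref{concave} give a set $B_j$ with $|B_j|\leq\lceil2y_j\rceil\leq3y_j$ and
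\[
|B_1\cdots B_j|\geq n(1-e^{-2y_j\delta_{j-1}})\geq n(1-e^{-2\delta_j})\geq\delta_jn.
\]
Finally $\delta_{r-1}\geq1/(2y_r)$. Lemma \ref{cover} with $t=\lfloor2y_r\log n\rfloor+1$ gives a set $B_r$ with $|B_r|\leq(2\log n+1)y_r$ and $|G\setminus B_1\cdots B_r|<1$. As $3\leq2\log n+1$, the lemma follows.
\end{proof}

It remains to verify the hypothesis of Theorem \ref{double} for large simple groups. In a classical group the number of orbits of a Borel subgroup grows with the rank, so we use a subgroup containing a Singer cycle instead. Singer cycles, parabolic subgroups and double cosets have been used in a similar spirit to construct minimal logarithmic signatures \cite{LT,SSM}.

\begin{lem}\label{singer}
Let $W$ be a vector space of dimension $m\geq2$ over a finite field $F$. Then $\SL(W)$ has a solvable subgroup $R$ with two orbits on the points and two orbits on the hyperplanes of $W$.
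\end{lem}
\begin{proof}
Identify $W$ with $E\oplus F$, where $E$ is the extension of $F$ of degree $m-1$, with norm $\mathrm N$ and trace $\Tr$. Let $R$ consist of the maps
\[
\rho_{a,b}\colon(x,t)\mapsto(ax+tb,\ \mathrm N(a)^{-1}t)\qquad(a\in E^*,\ b\in E).
\]
They have determinant $1$ and form a metabelian group. The maps $\rho_{a,0}$ are transitive on the points of $E$, and the maps $\rho_{1,b}$ are transitive on the remaining points. The hyperplane $E$ is fixed. Every other hyperplane is the kernel of a functional $(x,t)\mapsto\Tr(ax)+t\,\Tr(b)$ with $a\neq0$, and so is the preimage under $\rho_{a,b}$ of the kernel of $(x,t)\mapsto\Tr(x)$.
\end{proof}

\begin{pro}\label{simple}
Let $S$ be a simple group which is cyclic, alternating or of Lie type. Then $S$ has a proper subgroup $H$ and a solvable subgroup $P$ such that $S$ is a union of at most $240$ double cosets $PgH$.
\end{pro}
\begin{proof}
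We need a transitive action of $S$ of degree greater than $1$ in which a solvable subgroup has at most $240$ orbits. If $S$ is cyclic, take the regular action and $P=S$. If $S$ is alternating of degree $m$, it contains a cycle of length $m$ or $m-1$, which has at most two orbits in the natural action. If $S=\mathrm{PSL}_m(q)$, apply Lemma \ref{singer}.

If the $BN$-pair of $S$ has rank at most $3$, then $|\sW|\leq48$. If $\sW$ has type $F_4$, $E_6$, $E_7$ or $E_8$, then it has a parabolic subgroup of type $B_3$, $D_5$, $E_6$ or $E_7$, of index $24$, $27$, $56$ or $240$ respectively. In all these cases Proposition \ref{lie} applies with $P=\sB$. This covers every exceptional group, twisted or not.

We are left with the symplectic, unitary and orthogonal groups of Witt index at least $4$. Let $V$ be the natural module and $\beta$ its bilinear or hermitian form. We may assume that $\beta$ is nondegenerate, since orthogonal groups of odd dimension in characteristic $2$ are isomorphic to symplectic groups. Let $I$ be the full isometry group, and let $\Omega$ be $\mathrm{Sp}(V)$, $\mathrm{SU}(V)$ or $\Omega(V)$, so that $S$ is $\Omega$ modulo scalars. Then $S$ is transitive on the singular points of $V$, where singular means isotropic in the symplectic and unitary cases. Write
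\[
V=W\oplus W'\oplus D,
\]
where $W$ and $W'$ are maximal totally singular subspaces paired nondegenerately by $\beta$, and $D=(W\oplus W')^\perp$ has no nonzero singular vector. Then $\dim D\leq2$ and $W^\perp=W\oplus D$. Take $R\leq\SL(W)$ from Lemma \ref{singer}, and let $Q$ be the group of all isometries that stabilize $W$ and induce on it an element of $R$.

The group $Q$ is solvable. Indeed, it acts on $W$ through $R$, and this action determines its action on $V/W^\perp$. It acts on $W^\perp/W$ through the isometry group of $D$, which is cyclic or dihedral. The elements acting trivially on all three sections form a unipotent group.

Next we show that $Q$ has at most four orbits on singular points, each containing a point of $W$ or of $W'$. Let $v\notin W$ be a singular vector. Since $D$ has no nonzero singular vector, $v\notin W^\perp$. So there is a nonzero $v'\in W'$ with $\beta(w,v)=\beta(w,v')$ for all $w\in W$. The linear map $W\oplus\langle v\rangle\to W\oplus\langle v'\rangle$ which fixes $W$ pointwise and takes $v$ to $v'$ is an isometry. By Witt's theorem it extends to an isometry of $V$, which lies in $Q$. Thus every orbit contains a point of $W$ or of $W'$. Every element of $R$ extends to an element of $Q$ stabilizing $W'$, and $\langle v'\rangle\mapsto W\cap\langle v'\rangle^\perp$ is an equivariant bijection from the points of $W'$ to the hyperplanes of $W$. By Lemma \ref{singer}, there are at most $2+2$ orbits.

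Finally we pass to $Q\cap\Omega$. In the symplectic and orthogonal cases $|I:\Omega|\leq4$, so $Q\cap\Omega$ has at most $16$ orbits. In the unitary case, let $Q_D\leq Q$ be the group of isometries fixing $W\oplus W'$ pointwise. An element of $Q$ has determinant $1$ on $W$, hence also on $V/W^\perp$, and so it has the same determinant as some element of $Q_D$. Therefore $Q=(Q\cap\Omega)Q_D$. As $Q_D$ fixes a point in every $Q$-orbit, $Q\cap\Omega$ has the same orbits as $Q$. In each case we take for $P$ the image of $Q\cap\Omega$ in $S$.
\end{proof}

We can now prove the main result. From here on $C=480^2$; no effort has been made to optimize this value.

\begin{theorem}\label{main}
Let $G$ be a group, and let $x_1,\ldots,x_h\geq1$ be real numbers with $x_1\cdots x_h\geq|G|$. Then $G=A_1\cdots A_h$ for some subsets $A_i$ with $|A_i|\leq Cx_i$.
\end{theorem}
\begin{proof}
Every simple group $S$ has a proper subgroup $H$ such that $(S,H)$ is $480$-splittable. For the groups in Proposition \ref{simple} this follows from Theorem \ref{double}. For the other $27$ groups it follows from Lemma \ref{small} with $H=1$, since $2\log10^{54}+1<480$.

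Every nontrivial group $K$ has a simple quotient. By Lemma \ref{quot}, it therefore has a proper subgroup $L$ such that $(K,L)$ is $480$-splittable. Starting from $G$ and applying this repeatedly, we obtain a chain $G=G_0>\cdots>G_s=1$ in which every pair $(G_{j-1},G_j)$ is $480$-splittable. By Theorem \ref{chain}, $(G,1)$ is $C$-splittable.
\end{proof}

Together with Remark \ref{union}, this answers Rohrbach's question.

\begin{coro}\label{rohrbach}
For every $h\geq1$, every group of order $n$ has a basis of order $h$ with at most $Chn^{1/h}$ elements.
\end{coro}

\begin{coro}
For every $h\geq1$, every group of order $n$ has a Cayley graph of diameter at most $h$ and valency at most $2Chn^{1/h}$.
\end{coro}
\begin{proof}
Take the connection set $(A\cup A^{-1})\setminus\{1\}$, with $A$ as in Corollary \ref{rohrbach}.
\end{proof}

\section{Thin bases of subsets}
\label{sec:subsets}

We now turn to $\en(G)$. The method of \cite{ABS} is to cut the given set into small blocks and translate each block into one sparse random set. It requires a set of small doubling slightly larger than $\sqrt n$. We keep the blocks and the random set, but work in a union of right translates of a smaller set $Z$, which plays the part of a union of cosets. As in Section \ref{sec:groups}, the set we need comes from a suitable chain of subgroups.

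Call a nonabelian simple group $S$ \emph{narrow} if it has a Sylow subgroup whose normalizer is solvable and has index at most $|S|^{1/2}$.

\begin{lem}\label{narrow}
For every $\varepsilon>0$ there is a constant $c_\varepsilon$ such that every nonabelian simple group $S$ is narrow or has a faithful action of degree at most $c_\varepsilon|S|^\varepsilon$.
\end{lem}
\begin{proof}
Finitely many groups can be absorbed in $c_\varepsilon$. For large alternating groups the natural action suffices. A classical group whose natural module has dimension $d$ over $F$ acts faithfully on fewer than $|F|^d$ points, and has order at least $|F|^{\gamma d^2}$ for an absolute constant $\gamma>0$. This deals with $d\geq1/(\gamma\varepsilon)$. The remaining groups of Lie type have finitely many types and ranks. By Proposition \ref{lie}, all but finitely many of them satisfy $|S:\sB|\leq|\sW||\sU|\leq|\sT||\sU|=|\sB|$, and so are narrow.
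\end{proof}

\begin{lem}\label{middle}
Let $\varepsilon>0$. If $n$ is sufficiently large, then every group $G$ of order $n$ has a subset $Z$ with $n^{1/2-\varepsilon}\leq|Z|\leq n^{1/2}$ and $|ZZ|\leq2|Z|$.
\end{lem}
\begin{proof}
For a group $K$, let $f(K)$ be the product of the orders of its narrow composition factors, counted with multiplicity. Since $f(G)\leq n$, we may choose $K\leq G$ minimal subject to $|K|^2/f(K)\geq n$. In particular $|K|\geq\sqrt n$.

We claim that $f(K)=1$. Otherwise $K$ has a chief factor $M/N\cong S^t$ with $S$ narrow. Let $p$ be a prime such that the normalizer $S_0$ of a Sylow $p$-subgroup of $S$ is solvable and has index at most $|S|^{1/2}$. Let $Q/N$ be a Sylow $p$-subgroup of $M/N$, and set $K^*=N_K(Q)$. The Frattini argument gives $K=MK^*$. Hence $K^*/(M\cap K^*)\cong K/M$, while $(M\cap K^*)/N\cong S_0^t$ is solvable. Therefore
\[
f(K^*)=f(K)/|S|^t\quad\text{and}\quad1<|K:K^*|=|S:S_0|^t\leq|S|^{t/2}.
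\]
So $|K^*|^2/f(K^*)\geq n$, contrary to the minimality of $K$.

By Lemma \ref{narrow}, every nonabelian composition factor of $K$ has a faithful action of degree at most $c_{\varepsilon/2}n^{\varepsilon/2}\leq n^\varepsilon$. Refine a composition series of $K$ by stabilizing the points of these actions one after another. This gives a chain $1=K_0<\cdots<K_s=K$ in which each $K_{j-1}$ has index at most $n^\varepsilon$ in $K_j$ or is normal of prime index in $K_j$. Choose $j$ with $|K_{j-1}|<\sqrt n\leq|K_j|$. If $|K_j:K_{j-1}|\leq n^\varepsilon$, take $Z=K_{j-1}$. Otherwise take $g\in K_j\setminus K_{j-1}$, and put $a=\lfloor\sqrt n/|K_{j-1}|\rfloor$ and $Z=[g]_aK_{j-1}$. Since $1\leq a\leq|K_j:K_{j-1}|$, we have $|Z|=a|K_{j-1}|$, which lies between $\sqrt n/2$ and $\sqrt n$. Moreover $ZZ=[g]_{2a-1}K_{j-1}$ has at most $2|Z|$ elements.
\end{proof}

The lower bound in the next theorem is the counting argument of Erd\H{o}s and Newman \cite{EN}, with the constant made explicit.

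\begin{theorem}\label{en}
As $n\to\infty$, uniformly over all groups $G$ of order $n$,
\[
\en(G)=(4+o(1))\frac{\sqrt n\,\log\log n}{\log n}.
\]
\end{theorem}
\begin{proof}
Write $L=\log n$ and $\lambda=\log\log n$, and assume that $n$ is large.

\emph{Lower bound.} Fix $0<c<4$, and put $a=\lfloor\sqrt n\rfloor$ and $b=\lfloor c\sqrt n\lambda/L\rfloor$. Suppose that $\en(G)\leq b$. Then every $a$-subset of $G$ lies in $BB$ for some $b$-subset $B$, so $\binom na\leq\binom nb\binom{b^2}a$. Since $a\leq b^2\leq n$, this gives
\[
(n/b^2)^a\leq\binom nb\leq(en/b)^b.
\]
The logarithm of the left side is $(2+o(1))\sqrt n\lambda$, and that of the right side is $(c/2+o(1))\sqrt n\lambda$. This is a contradiction.

\emph{Upper bound.} Fix $0<\varepsilon<1/4$, and let $A\subseteq G$ with $|A|\leq\sqrt n$. Take $Z$ from Lemma \ref{middle}. Put $m=\sqrt nL\lambda$ and $t=\lceil2m/|Z|\rceil$, so that $2m\leq t|Z|\leq3m$. By Lemma \ref{cover} and \eqref{concave}, there is a set $T$ with $|T|\leq t$ such that $X=ZT$ satisfies
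\[
|X|\geq n(1-e^{-2m/n})\geq m\quad\text{and}\quad|ZX|\leq|ZZ|\,t\leq6m.
\]
By Lemma \ref{cover} again, there is a set $Y$ with $|Y|\leq\lceil\sqrt n/L\rceil$ such that $A_0=A\setminus YX$ has at most $\sqrt ne^{-\lambda}=\sqrt n/L$ elements. Set
\[
\rho=\frac1{L^2\lambda},\qquad
k=\left\lfloor\frac{(1/2-2\varepsilon)L}{\log(1/\rho)}\right\rfloor
=\Bigl(\frac14-\varepsilon+o(1)\Bigr)\frac L\lambda.
\]
Then $\rho^k|Z|\geq n^\varepsilon$. Assign each element of $A\setminus A_0$ to one $y\in Y$ such that $yX$ contains it. Divide the elements assigned to each $y$ into blocks of size $k$ and at most one smaller nonempty block. There are at most $\sqrt n/k+|Y|$ blocks in all.

Let $U$ be a random subset of $ZX$ containing each element independently with probability $\rho$. By Markov's inequality, $|U|\leq12\sqrt n/L$ with probability at least $1/2$. Consider a block $D$ assigned to $y$, and put $E=y^{-1}D\subseteq X$. The translates $zE$ with $z\in Z$ lie in $ZX$. If $zE$ meets $z'E$, then $z'\in zEE^{-1}$, a set of size at most $k^2$. So we can greedily select at least $|Z|/k^2$ pairwise disjoint translates. The probability that none of them lies in $U$ is at most
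\[
(1-\rho^k)^{|Z|/k^2}\leq\exp(-n^\varepsilon/k^2).
\]
Summed over all blocks, these probabilities tend to $0$.

Hence we can fix $U$ with $|U|\leq12\sqrt n/L$ such that every block $D$, with its element $y$, satisfies $zy^{-1}D\subseteq U$ for some $z\in Z$. Putting $g_D=yz^{-1}$, we get $D\subseteq g_DU$. Let $B$ consist of the identity, the elements of $A_0\cup U$ and all the $g_D$. Then $A\subseteq BB$ and
\[
|B|\leq\frac{\sqrt n}k+O\Bigl(\frac{\sqrt n}L\Bigr)
=\Bigl(\frac4{1-4\varepsilon}+o(1)\Bigr)\frac{\sqrt n\,\lambda}L.
\]
None of the estimates depends on $G$ or $A$, and $\varepsilon$ is arbitrary.
\end{proof}

In particular, the bound with constant $50$ from \cite{ABS} holds in every sufficiently large group.

\section{Examples and problems}
\label{sec:ep}

The first example is a standard count. It shows that the factor $h$ in Corollary \ref{rohrbach} cannot be replaced by a function of smaller order.

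\begin{exam}\label{abelian}
Every basis $A$ of order $h$ of an abelian group of order $n$ satisfies $|A|\geq h(n^{1/h}/e-1)$.
\end{exam}
\begin{proof}
A product depends only on the multiset of its factors. Hence
\[
n\leq\binom{|A|+h-1}h\leq\Bigl(\frac{e(|A|+h)}h\Bigr)^h.\qedhere
\]
\end{proof}

For a specific family, Theorems \ref{double} and \ref{chain} give a much smaller constant and do not need the classification.

\begin{exam}
If $G=\SL_m(q)$, then $(G,1)$ is $16$-splittable. So $G$ has a basis of order $h$ with at most $16h|G|^{1/h}$ elements, for all $m$, $q$ and $h$.
\end{exam}
\begin{proof}
Let $m\geq2$. Let $H$ be the stabilizer of the point spanned by the first basis vector, and let $K\cong\SL_{m-1}(q)$ consist of the matrices $\mathrm{diag}(1,M)$ in $G$. By Lemma \ref{singer} and Theorem \ref{double}, $(G,H)$ is $4$-splittable. Also $H=PK$, where $P$ is the solvable group of upper triangular matrices in $G$, so $(H,K)$ is $2$-splittable. Repeat this in $K$, and apply Theorem \ref{chain} to the resulting chain.
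\end{proof}

Let $c^*(h)$ be the least constant admissible in Rohrbach's problem. Corollary \ref{rohrbach} and Example \ref{abelian} give $h/e\leq c^*(h)\leq Ch$.

\begin{problem}
Does $c^*(h)/h$ converge? Does the bound $2h-1$ of \cite{KL2} hold for all groups?
\end{problem}

The proof of Theorem \ref{main} uses only one action of each simple group. By Theorem \ref{chain} and Lemma \ref{quot}, the following question reduces to primitive permutation groups. Theorem \ref{double} answers it for solvable $G$.

\begin{problem}
Is there an absolute constant $c$ such that every pair $(G,H)$ is $c$-splittable?
\end{problem}

\begin{thebibliography}{99}

\bibitem{ABS} N. Alon, B. Bukh and B. Sudakov, Discrete Kakeya-type problems and small bases, Israel J. Math. 174 (2009), 285--301.

\bibitem{BSS} M. Bachrat\'y, J. \v{S}iagiov\'a and J. \v{S}ir\'a\v{n}, Asymptotically approaching the Moore bound for diameter three by Cayley graphs, J. Combin. Theory Ser. B 134 (2019), 203--217.

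\bibitem{BH} E. A. Bertram and M. Herzog, On medium-size subgroups and bases of finite groups, J. Combin. Theory Ser. A 57 (1991), 1--14.

\bibitem{CK} W. Cames van Batenburg and S. Korsky, Asymptotically attaining the Moore bound, arXiv:2608.03965.

\bibitem{Ca} R. W. Carter, Simple Groups of Lie Type, Wiley, London, 1972.

\bibitem{CMS} D. Christofides, K. Markstr\"om and C. Savvidou, Diameter thresholds of random Cayley graphs, arXiv:2605.29457.

\bibitem{EN} P. Erd\H{o}s and D. J. Newman, Bases for sets of integers, J. Number Theory 9 (1977), 420--425.

\bibitem{FKL} L. Finkelstein, D. Kleitman and T. Leighton, Applying the classification theorem for finite simple groups to minimize pin count in uniform permutation architectures, in: VLSI Algorithms and Architectures, Lecture Notes in Comput. Sci. 319, Springer, 1988, 247--256.

\bibitem{J1} X.-D. Jia, Thin bases for finite abelian groups, J. Number Theory 36 (1990), 254--256.

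\bibitem{J2} X.-D. Jia, Thin bases for finite nilpotent groups, J. Number Theory 41 (1992), 303--313.

\bibitem{KL1} G. Kozma and A. Lev, Bases and decomposition numbers of finite groups, Arch. Math. 58 (1992), 417--424.

\bibitem{KL2} G. Kozma and A. Lev, On $h$-bases and $h$-decompositions of the finite solvable and alternating groups, J. Number Theory 49 (1994), 385--391.

\bibitem{LT} W. Lempken and Tran van Trung, On minimal logarithmic signatures of finite groups, Experiment. Math. 14 (2005), 257--269.

\bibitem{Na} M. B. Nathanson, On a problem of Rohrbach for finite groups, J. Number Theory 41 (1992), 69--76.

\bibitem{R1} H. Rohrbach, Ein Beitrag zur additiven Zahlentheorie, Math. Z. 42 (1937), 1--30.

\bibitem{R2} H. Rohrbach, Anwendung eines Satzes der additiven Zahlentheorie auf eine gruppentheoretische Frage, Math. Z. 42 (1937), 538--542.

\bibitem{SSM} N. Singhi, N. Singhi and S. S. Magliveras, Minimal logarithmic signatures for finite groups of Lie type, Des. Codes Cryptogr. 55 (2010), 243--260.

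\bibitem{Ta} D. E. Taylor, The Geometry of the Classical Groups, Heldermann, Berlin, 1992.

\bibitem{WZ} Y. Wang and J. Zhang, Perfect codes in vertex-transitive graphs, J. Combin. Theory Ser. A 196 (2023), 105737.

\end{thebibliography}
\end{document}
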